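\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Bl}{\mathrm{Bl}}

\title{Gromov--Witten invariants of quadric fibrations and irrationality of conic bundles over cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
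\maketitle

\begin{abstract}
Let $W\to B$ be a fibration in $d$-dimensional quadrics, with smooth total space and arbitrary degenerate fibers. We prove that the Hodge atoms of the quantum cohomology of $W$ contain $d$ copies of those of $B$. Combined with a vanishing theorem for holomorphic forms, this gives a Hodge-theoretic obstruction, in every dimension, to the rationality of all conic bundles over a given variety. In particular, no conic bundle over a very general cubic fourfold, Gushel--Mukai fourfold or cubic threefold is rational. An example shows that this property does not follow from stable irrationality of the base.
\end{abstract}

\tableofcontents

\section{Introduction}

The behavior of Gromov--Witten invariants under birational maps was first understood for special blow-ups, such as the blow-ups with convex normal bundle studied by Lai \cite{Lai}. Iritani \cite{Ir} later decomposed the quantum cohomology of an arbitrary blow-up. Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} extracted birational invariants from this decomposition, the Hodge atoms, and proved that a very general cubic fourfold is irrational. It is natural to ask whether such obstructions pass from a variety to the varieties fibered over it. The first case is the following.

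\begin{definition}
A \emph{conic bundle over $X$} is a variety $W$ with a dominant rational map $W\dashrightarrow X$ whose general fiber is an irreducible rational curve.
\end{definition}

Given an irrational variety $X$, the question is:
\begin{equation}\label{Q}
\text{can a conic bundle over } X \text{ be rational?}
\end{equation}
This can happen even when $X$ is not stably rational (Example~\ref{AM}). For the trivial bundle $X\times\bP^1$, irrationality was proved for cubic threefolds in \cite{GX} and for ordinary Gushel--Mukai threefolds in \cite{CCKKM}. The projective bundle formula of \cite{IK} gives the atoms of that bundle, but it does not apply to a conic bundle with singular fibers or with a nontrivial Brauer class.

In this paper we treat all conic bundles at once. Varieties are defined over $\C$. For a smooth projective $X$ of dimension $n$, let $T(X)$ be the smallest rational Hodge substructure of $H^n(X,\Q)$ whose complexification contains $H^{n-1,1}$. For a smooth projective $S$ of dimension $k$, let $T_0(S)\subset H^k(S,\Q)$ be the smallest one whose complexification contains $H^{k,0}$.

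\begin{theorem}\label{main}
Let $X$ be smooth and projective of dimension $n\ge3$, with $h^{n-2,0}(X)=0$. Assume that $h^{n-1,1}(X)=1$ or that $\operatorname{End}_{\rm Hdg}T(X)=\Q$. Suppose that some conic bundle over $X$ is rational, or more generally is birational to $Y\times\bP^2$ for some variety $Y$. Then there is a smooth projective variety $S$ of dimension $n-2$ with
\[
p_g(S)=h^{n-1,1}(X)\qquad\text{and}\qquad T(X)\cong T_0(S)(-1).
\]
\end{theorem}

Thus $T(X)$ must be the whole of $T_0(S)$, and not only a summand. This is very restrictive.

\begin{corollary}\label{four}
Let $X$ be a smooth projective fourfold with $h^{2,0}=0$ and $h^{3,1}=1$. If some conic bundle over $X$ is rational, then $T(X)\cong T_0(\Sigma)(-1)$ for a projective K3 surface $\Sigma$. In particular, every conic bundle over a very general cubic fourfold or Gushel--Mukai fourfold is irrational.
\end{corollary}

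\begin{corollary}\label{three}
Every conic bundle over a very general cubic threefold is irrational.
\end{corollary}

For a cubic fourfold, Gu\'er\'e \cite{Gu} derived the K3 condition in Corollary~\ref{four} from the rationality of $X$ itself. A related irrationality criterion for fourfolds, which also avoids computing their quantum products, is given in \cite{BFGMP}.

The main step toward Theorem~\ref{main} is a formula for quadric fibrations. We write $\bP(E)$ for the bundle of lines in $E$.

\begin{definition}\label{qf}
A \emph{quadric fibration} of relative dimension $d\ge1$ over a smooth projective variety $B$ is a smooth connected hypersurface $W\subset\bP(E)$ defined by a nonzero quadratic form $q:\operatorname{Sym}^2E\to L$. Here $E$ is a vector bundle of rank $d+2$ on $B$ and $L$ is a line bundle.
\end{definition}

No condition is placed on the degenerate fibers, and $W\to B$ need not be flat. Let $[Y]$ denote the formal sum of the atoms of $Y$ (Definition~\ref{atoms}).

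\begin{theorem}\label{quadric}
If $W\to B$ is a quadric fibration of relative dimension $d$, then
\[
[W]=d\,[B]+R,
\]
where $R$ is a sum of atoms with non-negative coefficients.
\end{theorem}

This is the quantum counterpart of Kuznetsov's decomposition of $D^b(W)$, for flat $W\to B$, into $d$ copies of $D^b(B)$ and a Clifford component \cite{Ku}. For standard conic bundles over rational surfaces, Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ} compute the fiberwise quantum product, split it into two factors, and use one of them to prove Shokurov's conjecture. The difficulty in Theorem~\ref{quadric} is to identify a factor with the full quantum cohomology of the base. This involves all the curves that are not contained in fibers.

The second part of the paper is a vanishing theorem for insertions that come from holomorphic forms (Lemma~\ref{vanish}). It implies that on a variety of dimension at most $k+1$, the holomorphic $k$-forms cannot be separated by the decomposition into atoms (Theorem~\ref{forms}).

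The tools used are the blow-up and projective bundle formulas for atoms, weak factorization \cite{AKMW}, and Sarkisov's standard models \cite{Sa}. To prove Theorem~\ref{quadric} we do not count any curve outside the fibers. We add $j$ hyperbolic planes to $q$. Each addition is a blow-up followed by a blow-down, as in hyperbolic reduction \cite{KS}, and adds $2[B]$ to the atoms. On the other hand, the new fibers have Fano index $d+2j$, and a Newton polygon argument shows that all but a bounded number of atoms occur in groups of $d+2j$. For large $j$, these two facts force the formula.

We do not prove stable irrationality of cubic fourfolds. Remark~\ref{limit} explains why the method stops at fibers of dimension one.

\section{Preliminaries and notation}

From now on, varieties are smooth, projective and connected unless they are given only up to birational equivalence. We write $H^*(Y)=H^*(Y,\C)$ and $b(Y)=\dim H^*(Y)$.

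Let $G$ be the Hodge group. For a finite collection of varieties, it is the smallest $\Q$-algebraic group of automorphisms of their rational cohomology whose real points contain the circle acting on $H^{p,q}$ by $u^{p-q}$. Each argument below involves finitely many varieties at a time, and we regard $G$ as the inverse limit over all collections. The group $G$ is pro-reductive. Its invariants in a tensor product of cohomology groups are spanned by the Hodge classes, and it acts trivially on Tate twists.

A representation of $G$ over an algebraically closed field containing $\C$ is the base change of a complex representation, unique up to isomorphism. We identify the two. For a finite-dimensional representation $M$, put
\[
M_k=\{x\in M:\text{the circle acts on }x\text{ by }u^k\},
\]
and let $U_k(M)\subset M$ be the subrepresentation generated by $M_k$. We abbreviate $U_k(H^*(Y))$ to $U_k(Y)$.

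Choose a homogeneous basis $\phi_0=1,\phi_1,\dots,\phi_s$ of the Hodge classes of $Y$, with $\phi_a\in H^{2|\phi_a|}(Y)$, and put $\tau=\sum t_a\phi_a$. Let $\Lambda_Y$ be the ring of formal power series over $\C$ in the $t_a$ and the monomials $Q^\beta$, where $\beta$ runs over effective curve classes modulo torsion. It is a domain. Let $\F_Y$ be an algebraic closure of its fraction field. The quantum product is defined by
\[
(x\star y,z)=\sum_{\beta,m}\frac{Q^\beta}{m!}\,
\langle x,y,z,\tau,\dots,\tau\rangle^Y_{0,m+3,\beta},
\]
where $(\ ,\ )$ is the Poincar\'e pairing. Put
\[
\kappa=\Big(c_1(Y)+\sum_a(1-|\phi_a|)\,t_a\phi_a\Big)\star\ \ \in\operatorname{End}\big(H^*(Y)\otimes\Lambda_Y\big).
\]
The operator $\kappa$ has the following properties.
\begin{enumerate}
\item It is self-adjoint for the Poincar\'e pairing.
\item It commutes with $G$, because virtual classes are algebraic.
\item It is homogeneous of degree one, where $H^i(Y)$ has degree $i/2$, $\deg Q^\beta=c_1(Y)\cdot\beta$ and $\deg t_a=1-|\phi_a|$.
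\end{enumerate}

\begin{definition}\label{atoms}
The \emph{atoms} of $Y$ are the generalized eigenspaces of $\kappa$ on $H^*(Y)\otimes\F_Y$, regarded as representations of $G$. Let $\mathcal A$ be the free abelian group on the isomorphism classes of nonzero finite-dimensional representations of $G$. We write $[Y]\in\mathcal A$ for the sum of the atoms, with one term for each distinct eigenvalue.
\end{definition}

A reducible representation is a single generator of $\mathcal A$. An element of $\mathcal A$ is \emph{effective} if its coefficients are non-negative. Dimension extends additively to $\mathcal A$, and $\dim[Y]=b(Y)$. The element $[Y]$ is the Hodge-atomic composition of \cite{KKPY}, where we retain only the representation underlying each atom. Algebraic formulations of this kind are used in \cite{Gu,CKPZ}. We use the following known result.

\begin{theorem}[\cite{Ir}, \cite{IK}, {\cite[\S\S4--5]{KKPY}}]\label{known}
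If $Z\subset Y$ has codimension $r\ge2$, then
\[
[\Bl_ZY]=[Y]+(r-1)[Z].
\]
If $E$ is a vector bundle of rank $r$ on $Y$, then $[\bP(E)]=r[Y]$.
\end{theorem}

The results of \cite{Ir,IK} decompose quantum cohomology, compatibly with $\kappa$, after an invertible change of parameters. The compatibility with $G$, and the resulting statement for atoms, are in \cite{KKPY}.

\section{Blow-ups of quadric fibrations}

\subsection{Adding a hyperbolic plane}

Let $W\subset\bP(E)$ be a quadric fibration of relative dimension $d$ over $B$. Put $E'=E\oplus\sO_B\oplus L$, and define
\[
W'=\{q(v)+xy=0\}\subset\bP(E'),\qquad (v,x,y)\in E'.
\]

\begin{lemma}\label{hyperbolic}
$W'$ is a quadric fibration of relative dimension $d+2$, and
\[
[W']=[W]+2[B].
\]
\end{lemma}

\begin{proof}
Where $(x,y)\ne(0,0)$, the equation has a nonzero derivative in $x$ or in $y$. Where $x=y=0$, its derivative along $\bP(E)$ is nonzero, because $W$ is smooth. Hence $W'$ is smooth.

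The section $\Gamma=\{v=x=0\}\cong B$ lies in $W'$ and has codimension $d+2$ there. Projection from $\Gamma$ identifies $\Bl_\Gamma\bP(E')$ with the $\bP^1$-bundle $\bP(\sO(-1)\oplus L)$ over $\bP(E\oplus\sO_B)$. In fiber coordinates $[u:y]$, the blow-down map is
\[
([v:x],[u:y])\longmapsto[uv:ux:y].
\]
The equation of $W'$ pulls back to $u\,(u\,q(v)+xy)$. So $\Bl_\Gamma W'$ is the hypersurface $u\,q(v)+xy=0$.

This hypersurface is also the blow-up of $\bP(E\oplus\sO_B)$ along the codimension two complete intersection $\{q=x=0\}=W$. Therefore
\[
\Bl_\Gamma W'\cong\Bl_W\bP(E\oplus\sO_B).
\]
In particular $W'$ is connected. Theorem~\ref{known} gives
\[
[W']+(d+1)[B]=(d+3)[B]+[W].\qedhere
\]
\end{proof}

\subsection{Curves in the fibers}

In this subsection and the next, $\pi:W\to B$ is a quadric fibration of relative dimension $d\ge3$. Let $h$ be the restriction of $c_1(\sO_{\bP(E)}(1))$. It is $\pi$-ample, and adjunction gives
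\begin{equation}\label{c1}
c_1(W)=d\,h+\pi^*c
\end{equation}
for a divisor class $c$ on $B$. A general fiber $i:F\hookrightarrow W$ is a smooth quadric.

Call an effective class $\beta$ \emph{vertical} if $\pi_*\beta=0$. Define
\[
(x\star_v y,z)=\sum_{\beta\text{ vertical}}\langle x,y,z\rangle^W_{0,3,\beta}.
\]
The sum is finite: the dimension constraint bounds $c_1(W)\cdot\beta=d\,h\cdot\beta$, and there are finitely many vertical classes of bounded $h$-degree.

\begin{lemma}\label{vertical}
The operator $c_1(W)\star_v$ on $H^*(W)$ has at least $d\,b(B)$ nonzero eigenvalues, counted with multiplicity.
\end{lemma}

\begin{proof}
For vertical $\beta$, all the maps $\pi\circ\ev_j$ on $\M_{0,3}(W,\beta)$ agree. Call this map $g$. It follows that $h\star_v$ commutes with cup product by $\pi^*a$, for every $a\in H^*(B)$. By the divisor equation, $\pi^*c\,\star_v$ is cup product with $\pi^*c$, which is nilpotent. By \eqref{c1}, it is enough to prove the lemma for $h\star_v$.

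Over the open set where $\pi$ is smooth, the virtual class of $\M_{0,3}(W,\beta)$ is the one defined by the obstruction theory relative to $B$. Indeed, for a genus-$0$ stable map $f:C\to W$ into a fiber, $f^*\pi^*T_B$ is trivial and so has no $H^1$. By base change \cite{BF}, the Gysin restriction of this class to the fiber of $g$ over a general point is the sum of the virtual classes of $F$ in the classes mapping to $\beta$. Since $\pi^*[\pt]\cup y=i_*i^*y$, we obtain
\begin{equation}\label{fiber}
h\star_v(i_*i^*y)=i_*(h\star_F i^*y)\qquad(y\in H^*(W)).
\end{equation}
Here $\star_F$ is the small quantum product of $F$ with the Novikov variable set to $1$.

On the quadric one has \cite{Be}
\[
h\star_Fh^j=h^{j+1}\quad(j\le d-2),\qquad
h\star_Fh^{d-1}=h^d+2,\qquad h\star_Fh^d=2h,
\]
where the powers are cup powers. So $h\star_F$ has characteristic polynomial $x^{d+1}-4x$ on the span of $1,h,\dots,h^d$. The map $i_*$ is injective on this span, as one sees by pairing with powers of $h$.

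Fix $\lambda$ with $\lambda^d=4$. By \eqref{fiber}, $h\star_v$ has an eigenvector $\pi^*[\pt]\cup w\neq0$ with eigenvalue $\lambda$. Let $V_\lambda\subset H^*(W)$ be the generalized $\lambda$-eigenspace of $h\star_v$, and let $w_\lambda$ be the component of $w$ in $V_\lambda$. Cup product with classes from $B$ preserves the generalized eigenspaces. Hence $\pi^*[\pt]\cup w_\lambda=\pi^*[\pt]\cup w\ne0$, and we have a map
\[
H^*(B)\longrightarrow V_\lambda,\qquad a\longmapsto\pi^*a\cup w_\lambda .
\]
Its kernel is an ideal of $H^*(B)$ that does not contain $[\pt]$. By Poincar\'e duality, every nonzero ideal contains $[\pt]$. So the map is injective and $\dim V_\lambda\ge b(B)$. There are $d$ choices of $\lambda$.
\end{proof}

\subsection{Divisibility of the atoms}

We now take all curve classes into account.

\begin{proposition}\label{divisible}
If $d\ge3$, there are effective $A,R\in\mathcal A$ with
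\[
[W]=d\,A+R,\qquad \dim R\le b(W)-d\,b(B).
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: a valuation.} Choose an integral divisor class $D$ on $B$ such that $h+\pi^*D$ is ample on $W$ and $dD-c$ is ample on $B$. Put
\[
\operatorname{val}(Q^\beta)=d\,(h+\pi^*D)\cdot\beta,\qquad \operatorname{val}(t_a)=d.
\]
The value of a nonzero series is the least value of a monomial occurring in it. Only finitely many monomials have bounded value, and the lowest terms of a product are the product of the lowest terms. So this defines a valuation on $K=\operatorname{Frac}\Lambda_W$ with values in $d\Z$. Choose an extension to $\F_W$.

For a monomial $\mu=Q^\beta\prod t_a^{m_a}$, equation \eqref{c1} gives
\begin{equation}\label{excess}
\operatorname{val}(\mu)-\deg\mu=(dD-c)\cdot\pi_*\beta+\sum_a m_a(d-1+|\phi_a|)\ \ge0 .
\end{equation}
Equality holds exactly when $\beta$ is vertical and all $m_a$ are zero.

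\textbf{Step 2: eigenvalues of value one.} Put $N=b(W)$ and write
\[
\det(x-\kappa)=\sum_{j=0}^Na_jx^{N-j},\qquad
\det(x-c_1(W)\star_v)=\sum_{j=0}^N\bar a_jx^{N-j}.
\]
The series $a_j$ is homogeneous of degree $j$, so $\operatorname{val}(a_j)\ge j$ by \eqref{excess}. The number $\bar a_j$ is the sum of the coefficients of those monomials of $a_j$ for which \eqref{excess} is an equality. Thus $\bar a_j\ne0$ implies $\operatorname{val}(a_j)=j$.

By Lemma~\ref{vertical}, $\bar a_j\neq 0$ for some $j\ge d\,b(B)$. The Newton polygon of $\det(x-\kappa)$ therefore begins with a side of slope $1$ and length at least $d\,b(B)$. So at least $d\,b(B)$ eigenvalues of $\kappa$, counted with multiplicity, have value $1$.

Let $R$ be the sum of the atoms whose eigenvalue does not have value $1$. We have shown that $\dim R\le b(W)-d\,b(B)$.

\textbf{Step 3: Galois orbits.} Let $P\in K[x]$ be a monic irreducible factor of $\det(x-\kappa)$. Its roots are distinct, and $\operatorname{Aut}(\F_W/K)$ permutes them transitively. These automorphisms act on $H^*(W)\otimes\F_W$ and commute with $\kappa$ and with $G(\C)$. So each irreducible complex representation of $G$ has the same multiplicity in the generalized eigenspaces of all the roots of $P$. Hence these atoms are isomorphic.

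Suppose $\ell>0$ roots of $P$ have value $1$. Then the Newton polygon of $P$ has a side of slope $1$ and length $\ell$. The heights of its endpoints are values of elements of $K$, so they lie in $d\Z$. Their difference is $\ell$, so $d$ divides $\ell$. Summing over all $P$ shows that $[W]-R=dA$ with $A$ effective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quadric}]
Now let $d\ge1$ be arbitrary. Apply Lemma~\ref{hyperbolic} $j$ times, with $j\geq 1$. This gives a quadric fibration $W_j\to B$ of relative dimension $d_j=d+2j\ge3$, with
\[
[W_j]=[W]+2j[B],\qquad b(W_j)=b(W)+2j\,b(B).
\]
By Proposition~\ref{divisible}, $[W_j]=d_jA_j+R_j$, where $R_j$ is effective and
\[
\dim R_j\le b(W_j)-d_j\,b(B)=b(W)-d\,b(B).
\]
Comparing the two expressions for $[W_j]$ gives
\[
[W]-d[B]-R_j=d_j\,(A_j-[B]).
\]
A coefficient of an effective element is at most its dimension. So every coefficient on the left has absolute value at most $2b(W)+d\,b(B)$, a bound independent of $j$. Every coefficient on the right is divisible by $d_j$. For large $j$ both sides vanish, and $[W]=d[B]+R_j$.
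\end{proof}

\section{A vanishing theorem and irrationality}

\subsection{Insertions of holomorphic forms}

\begin{lemma}\label{vanish}
Let $f:Z\to S$ be a morphism to a non-uniruled variety of dimension $e$. Let $\sigma\in H^{p,q}(S)$ with $p=e$ or $q=e$. If $f_*\beta\ne0$, then every genus-$0$ invariant of $Z$ in class $\beta$ with an insertion of the form $f^*\sigma\cup a$ is zero.
\end{lemma}

\begin{proof}
Put the insertion at the first marked point. For a stable map of class $\beta$, the image of the domain in $S$ is a connected union of rational curves, and it is not a point. So the image of $f\circ\ev_1$ is a closed subset of $S$ covered by rational curves. It has dimension less than $e$.

The virtual class is a rational combination of classes pushed forward from smooth projective varieties $V$ mapping to the coarse moduli space. After blowing up $V$, the map $V\to S$ factors through a resolution of its image. That resolution has dimension less than $e$, so it has no cohomology of type $(p,q)$. Hence $\sigma$ pulls back to zero on every $V$.
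\end{proof}

\begin{theorem}\label{forms}
Let $k\ge1$, let $\dim Z\le k+1$, and let $M$ be an atom of $Z$ with $M_k\ne0$. Then one of the following holds:
\begin{enumerate}
\item $U_k(M)\cong U_k(S)$ for some variety $S$ of dimension $k$;
\item $U_k(M)\cong U\oplus U$ for some representation $U$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $V=H^*(Z)_k$. Since $V\ne0$, we have $\dim Z\ge k$. The operator $\kappa$ preserves $V\otimes\F_Z$, and $M_k$ is one of its generalized eigenspaces there.

\textbf{Case 1: $\dim Z=k$.} Here $V=H^{k,0}(Z)\neq 0$, so $Z$ is not uniruled. By Lemma~\ref{vanish} with $f=\mathrm{id}$, quantum multiplication acts on $V$ by cup product. Hodge classes of positive degree annihilate $V$, so $\kappa=t_0$ on $V$. Thus $M_k=V\otimes\F_Z$, and (1) holds with $S=Z$.

In the remaining cases $\dim Z=k+1$. Let $\ell$ be an ample class. By hard Lefschetz, cup product with $\ell$ is a $G$-isomorphism $H^k(Z)\to H^{k+2}(Z)$. Hence
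\[
V=H^{k,0}(Z)\oplus H^{k+1,1}(Z)=H^{k,0}(Z)\oplus\ell H^{k,0}(Z).
\]

\textbf{Case 2: $\dim Z=k+1$ and $Z$ is not uniruled.} As in Case 1, $\kappa=t_0$ on $H^{k+1,1}$ and on $H^{1,k+1}$. For $\sigma\in H^{k,0}$ and $\eta\in H^{1,k+1}$, self-adjointness gives
\[
((\kappa-t_0)\sigma,\eta)=(\sigma,(\kappa-t_0)\eta)=0.
\]
The space $H^{1,k+1}$ is dual to $H^{k,0}$, so $(\kappa-t_0)\sigma$ lies in $H^{k+1,1}\otimes\F_Z$. Thus $(\kappa-t_0)^2=0$ on $V$, and $M_k=V\otimes\F_Z$. Then (2) holds with $U=U_k(H^k(Z))$.

\textbf{Case 3: $\dim Z=k+1$ and $Z$ is uniruled.} Let $f:Z\dashrightarrow S$ be the maximal rationally connected fibration, with $S$ smooth and projective. Holomorphic forms on $Z$ are pulled back from $S$ (see \cite[Ch.~IV]{Ko}). Since $H^{k,0}(Z)\ne0$, we have $\dim S=k$, and $S$ is not uniruled.

By Theorem~\ref{known}, $M$ remains an atom after blowing up smooth centers. So we may assume that $f$ is a morphism. The $G$-equivariant map
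\[
H^k(S)\otimes\C^2\longrightarrow H^*(Z),\qquad(\alpha,\alpha')\longmapsto f^*\alpha+\ell f^*\alpha'
\]
is injective, and it identifies $H^{k,0}(S)\otimes\C^2$ with $V$. Likewise it identifies $H^{0,k}(S)\otimes\C^2$ with $H^*(Z)_{-k}$, which is dual to $V$.

Take $\sigma\in H^{k,0}(S)$, $\eta\in H^{0,k}(S)$ and $a,a'\in\{1,\ell\}$. Consider the invariants that contribute to
\[
(\kappa(a f^*\sigma),\,a'f^*\eta).
\]
Those with $f_*\beta\ne0$ vanish by Lemma~\ref{vanish}. If $f_*\beta=0$, all the maps $f\circ\ev_j$ agree with a single map $g$. The classes $\sigma$ and $\eta$ then enter only through
\[
g^*(\sigma\cup\eta)=\Big(\int_S\sigma\cup\eta\Big)\,g^*[\pt].
\]
Consequently
\[
(\kappa(af^*\sigma),a'f^*\eta)=c_{aa'}\int_S\sigma\cup\eta,\qquad
(af^*\sigma,a'f^*\eta)=p_{aa'}\int_S\sigma\cup\eta,
\]
where $c_{aa'}\in\Lambda_Z$ and $p_{aa'}\in\C$ do not depend on $\sigma$ or $\eta$. The matrix $(p_{aa'})$ is invertible by Poincar\'e duality.

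So $\kappa$ acts on $H^{k,0}(S)\otimes\F_Z^2$ as $1\otimes m$ for a $2\times2$ matrix $m$. It follows that $M_k=H^{k,0}(S)\otimes P$, where $P$ is a generalized eigenspace of $m$, and hence $U_k(M)\cong U_k(S)\otimes P$. This gives (1) if $\dim P=1$, and (2) if $\dim P=2$.
\end{proof}

\subsection{Conic bundles}

We use Sarkisov's theorem \cite[Theorem~1.13]{Sa} in the following form. Every conic bundle over $X$ is birational to a flat conic bundle $W\to B$, with $W$ and $B$ smooth and projective and with $B$ birational to $X$. The relative anticanonical embedding realizes $W$ as a hypersurface of relative degree two in a $\bP^2$-bundle $\bP(E)$. So $W\to B$ is a quadric fibration of relative dimension one.

\begin{proof}[Proof of Theorem~\ref{main}]
Put $k=n-2$. Since $h^{n,2}=h^{n-2,0}=0$, we have $H^*(X)_k=H^{n-1,1}(X)$. The representation $U=U_k(X)$ is irreducible. If $h^{n-1,1}=1$, this holds because $U$ is semisimple and is generated by its one-dimensional weight space $U_k$. If $\operatorname{End}_{\rm Hdg}T(X)=\Q$, it holds because $T(X)_\C$ is irreducible and contains $U\neq 0$.

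We claim that $U\cong U_k(S)$ for some variety $S$ of dimension $k$. Suppose not. Define a homomorphism $\nu:\mathcal A\to\Z$ on generators by
\[
\nu(M)=\begin{cases}1&\text{if }U_k(M)\cong U,\\0&\text{otherwise.}\end{cases}
\]
Since $U$ is irreducible, Theorem~\ref{forms} gives
\begin{equation}\label{small}
\nu[Z]=0\qquad\text{whenever }\dim Z\le n-1.
\end{equation}
By weak factorization \cite{AKMW}, birational varieties are connected by blow-ups and blow-downs of smooth projective varieties along smooth centers of codimension at least two. So \eqref{small} and Theorem~\ref{known} show that $\nu[\,\cdot\,]$ is a birational invariant in dimensions at most $n+1$.

The representation $U$ is the direct sum of the $U_k(M)$ over the atoms $M$ of $X$. Exactly one of these is nonzero, so $\nu[X]=1$. Let $W\to B$ be a Sarkisov model of the given conic bundle. Theorem~\ref{quadric} gives
\[
\nu[W]\ \ge\ \nu[B]=\nu[X]=1.
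\]
On the other hand, $W$ is birational to $Y\times\bP^2$, where we may take $Y$ smooth and projective of dimension $n-1$. Hence $\nu[W]=3\nu[Y]=0$. This contradiction proves the claim.

Comparing the weight $k$ spaces of $U$ and $U_k(S)$ gives $p_g(S)=h^{n-1,1}(X)$. Every copy of $U$ in $H^n(X)$ contains a nonzero vector of weight $k$, so $U$ occurs there exactly once. Therefore $T(X)$ is the unique irreducible rational summand whose complexification contains $U$. The same argument applies to $T_0(S)$.

These two irreducible rational representations of $G$ have a common constituent over $\C$, so they are isomorphic. An isomorphism preserves $p-q$, and the weights are $n$ and $n-2$. Thus $T(X)\cong T_0(S)(-1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{four}]
Theorem~\ref{main} gives a surface $S$ with $p_g(S)=1$ and $T(X)\cong T_0(S)(-1)$. We may take $S$ minimal. The passage from $S$ to a K3 surface is an argument of the kind used by Morrison \cite{Mo}, and we include it.

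Noether's formula gives
\[
b_2(S)=22-8q(S)-K_S^2\le22.
\]
So the unimodular lattice $H^2(S,\Z)/\text{torsion}$ has signature $(3,m)$ with $m\le19$. Over $\Q$, a unimodular lattice is isometric to the diagonal form with entries $\pm1$ of the same signature. Hence $H^2(S,\Q)$ embeds isometrically in the rational K3 lattice.

By surjectivity of the period map, the image of $H^{2,0}(S)$ is the period of a K3 surface $\Sigma$, and $T_0(\Sigma)\cong T_0(S)$. The image of an ample class is a rational $(1,1)$-class of positive square, so $\Sigma$ is projective. In particular $\dim T(X)\le21$.

A very general cubic fourfold or Gushel--Mukai fourfold has $h^{2,0}=0$, $h^{3,1}=1$ and $\dim T(X)=22$ \cite{Ha,DIM}. So no conic bundle over it is rational.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{three}]
For a very general cubic threefold, $h^{1,0}=0$, $T(X)=H^3(X,\Q)$ and $\operatorname{End}_{\rm Hdg}T(X)=\Q$. If a conic bundle over $X$ were rational, Theorem~\ref{main} would make the intermediate Jacobian of $X$ isogenous to the Jacobian of a curve. This is excluded by de Gaay Fortman and Schreieder \cite{GS}.
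\end{proof}

\subsection{Examples and remarks}

\begin{example}\label{AM}
Take a general web of quadric surfaces in $\bP^3$. Let $X$ be a resolution of the variety of pairs consisting of a quadric in the web and a ruling of that quadric. This is the Artin--Mumford double solid, which is not stably rational \cite{AM,Be2}.

The variety of pairs $(Q,l)$, where $Q$ is in the web and $l\subset Q$ is a line, is a conic bundle over $X$. A general line lies on exactly one quadric of the web. So this conic bundle is birational to the Grassmannian $\mathrm{Gr}(2,4)$ and is rational. Thus Question~\eqref{Q} can have a positive answer when $X\times\bP^m$ is irrational for every $m$. In particular, Corollary~\ref{three} is not a formal consequence of the stable irrationality of very general cubic threefolds proved in \cite{EGS}.
\end{example}

\begin{example}
Let $X$ be a very general cubic fourfold. Every smooth divisor of bidegree $(a,2)$ in $X\times\bP^2$ is a conic bundle over $X$, and so is irrational. For $a=1,2$ these are Fano fivefolds. If $X$ is a very general cubic threefold, the smooth divisors of bidegree $(1,2)$ are irrational Fano fourfolds.
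\end{example}

\begin{remark}
Let $X$ be a very general cubic fourfold. It is unirational, so $\C(X)$ is a subfield of $\C(x_1,\dots,x_5)$. Corollary~\ref{four} says that for every embedding over $\C$ in which $\C(X)$ is algebraically closed, the resulting function field in one variable over $\C(X)$ has positive genus.
\end{remark}

\begin{remark}\label{limit}
Theorem~\ref{quadric} holds in every relative dimension, but the application to rationality uses $d=1$. When $d\ge2$, the base itself can be a center in a weak factorization for $W$, so its atoms give no obstruction. For this reason the argument does not decide the rationality of $X\times\bP^2$.
\end{remark}

\end{document}
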